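\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand\CC{\mathcal C}
\newcommand\MM{\mathcal M}
\newcommand\ZZ{\mathcal Z}
\newcommand\BB{\mathcal B}
\newcommand\TT{\mathcal T}
\newcommand\OO{\mathcal O}
\newcommand\CO{\mathcal C_{\mathcal O}}
\newcommand\BC{\mathbb C}
\newcommand\BQ{\mathbb Q}
\newcommand\BZ{\mathbb Z}
\newcommand\BK{\mathbb K}
\newcommand\mm{\mathfrak m}
\newcommand\ot{\otimes}
\newcommand\ol{\overline}
\newcommand\e{\varepsilon}
\DeclareMathOperator\FSexp{FSexp}
\DeclareMathOperator\FP{FP}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Tor{Tor}
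\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\id{id}
\DeclareMathOperator\len{len}

\title[Frobenius-Schur exponents and module categories]{Frobenius-Schur Exponents and Module Categories: Kashina's Conjecture up to a Factor of Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the Frobenius-Schur exponent of a complex spherical fusion category $\CC$ in terms of any indecomposable module category $\MM$ with a module trace: for each prime $p$, its $p$-part divides $(1-\zeta_p)\dim(\CC)\dim(\MM)$. Taking for $\MM$ the category of vector spaces, we find that the exponent of a semisimple Hopf algebra $H$ divides $2\dim(H)$. In particular, Kashina's conjecture holds in every odd dimension. Examples show that $\dim(\CC)\dim(\MM)$ is attained, and that the extra factor at $p=2$ is needed for general spherical categories.
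\end{abstract}
\maketitle

\section{Introduction}

The exponent of a semisimple complex Hopf algebra $H$ is the least $n\ge 1$ with $h_{(1)}\cdots h_{(n)}=\epsilon(h)1$ for all $h\in H$. For a group algebra it is the exponent of the group, and it divides the dimension by Lagrange's theorem. Kashina \cite{Kas} conjectured that $\exp(H)$ divides $\dim(H)$ for every $H$.

Etingof and Gelaki \cite{EG} proved that $\exp(H)$ divides $\dim(H)^3$, and to our knowledge this is still the best general divisibility in the literature. Kashina, Sommerh\"auser and Zhu \cite{KSZ} showed that the exponent and the dimension have the same prime factors. Ng and Schauenburg \cite{NS} extended the exponent to an invariant $\FSexp(\CC)$ of a spherical fusion category $\CC$, and identified it with the order of the twist of the center. It divides $\dim(\CC)^5$ by a theorem of Etingof \cite{E}. For the modules over a semisimple quasi-Hopf algebra they lowered the power to four \cite[Theorem 9.1]{NS}, and to two in the group-theoretical case (see also \cite{Nat}). More recently, Czenky, Plavnik and Schopieray \cite{CPS} bounded the size of the prime powers dividing $\FSexp(\CC)$, and Li \cite{Li} proved Kashina's conjecture for group-theoretical Hopf algebras.

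The square of the dimension is attained by quasi-Hopf algebras, so a linear bound has to use the fiber functor. We treat the fiber functor as a module category of rank one. Let $\MM$ be any indecomposable module category over $\CC$ with a module trace, scaled so that the dimensions $m_i$ of the simple objects are algebraic integers, and put $\dim(\MM)=\sum_i m_i^2$. Our main result, Theorem \ref{t:main}, states that
\[
 p^k\mid \FSexp(\CC)\quad\Longrightarrow\quad p^k\mid (1-\zeta_p)\dim(\CC)\dim(\MM)
\]
for every prime $p$, where $\zeta_p$ is a primitive $p$-th root of unity. For a semisimple Hopf algebra this gives
\[
 \exp(H)\mid 2\dim(H).
\]
Thus Kashina's conjecture is true at all odd primes, and it is true in full when $\dim(H)$ is odd. We have not been able to remove the factor $2$ in even dimension.

The proof measures the order of a root of unity $\zeta$ by the annihilator of its K\"ahler differential in a ring of $p$-adic integers, as in Fontaine's work \cite{Fon}. To differentiate the twist, we first need a form of $\CC$ over such a ring. Sections \ref{s:links}--\ref{s:proj} are auxiliary and construct this form. In section \ref{s:links} we show that the link invariants of the center are integral, using the harmonic maps of Gromov and Schoen \cite{GS}. Hodge theory has been applied to the same local systems by Godfard \cite{God}. In sections \ref{s:norm} and \ref{s:proj} we put a norm on $\CC$ and produce projective objects. The device of passing to a minimal seminorm is borrowed from Berkovich \cite{Ber} and Hamana \cite{Ham}.

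In section \ref{s:orders} we choose an integral form of $\MM$, adapting an argument of Kildetoft, Mackaay, Mazorchuk and Zimmermann \cite{KMMZ}. In section \ref{s:conn} we use it to differentiate the morphisms of $\CC$ at the cost of a factor $\dim(\MM)$. This can be seen as a quantitative form of the averaging behind Ocneanu rigidity \cite{ENO}. In section \ref{s:bounds} we observe that the twist of the tube algebra has derivative zero, and we deduce the bounds.

\section{Preliminaries}\label{s:prelim}

We fix notation and state the results that will be used without proof. Our general reference is \cite{EGNO}.

Let $\CC$ be a spherical fusion category over $\BC$, taken to be strict, with unit object $I$, pivotal trace $\tr$ and dimension $d$. We write $\Tr$ for the trace of a linear map and $\FP$ for Frobenius-Perron dimension. If $G\in\CC$ contains every simple object, the Frobenius-Perron theorem gives
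\begin{equation}\label{eq:FP}
 \dim\CC(G^{\ot m},Y)\sim \FP(Y)\FP(G)^m/\FP(\CC)\qquad(m\to\infty).
\end{equation}
The center $\ZZ=Z(\CC)$ is modular \cite{Mu}. We denote half-braidings by $e_X(V)\colon X\ot V\to V\ot X$. The twist $\theta_X$ is the left partial trace of $e_X(X)$, and $\FSexp(\CC)$ is the order of $\theta$ \cite[Theorem 5.5]{NS}. Let $X_l$ be the simple objects of $\ZZ$. By \cite[Corollary 3.1.11]{BK}, the projection of $Y\in\ZZ$ onto its $I$-isotypic part in $\ZZ$ is
\begin{equation}\label{eq:kirby}
 \sum_l \frac{d(X_l)}{\dim\ZZ}\cdot(\id_Y\text{ encircled by a loop colored }X_l).
\end{equation}

Let $\MM$ be an indecomposable semisimple left $\CC$-module category, also strict, with simple objects $M_i$. A \emph{module trace} \cite{Sch} is a cyclic, nondegenerate family of linear forms $\tr_\MM$ on the spaces $\End(M)$, such that an endomorphism of $V\ot M$ has the same trace as its left partial trace over $V$. Put $m_i=\tr_\MM(\id_{M_i})$ and $\dim(\MM)=\sum_i m_i^2$. \emph{We always assume that the $m_i$ are algebraic integers.} For $Z\in\CC$, choose dual bases $\iota_b\in\MM(M_j,Z\ot M_i)$ and $\pi_b\in\MM(Z\ot M_i,M_j)$. Then every $g\colon Y\ot Z\to Y'\ot Z$ satisfies the sliding identity
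\begin{equation}\label{eq:slide}
 \sum_{i,b}m_i\,(\id_{Y'}\ot\pi_b)(g\ot\id_{M_i})(\id_Y\ot\iota_b)=m_j\,\tr^r_Z(g)\ot\id_{M_j},
\end{equation}
where $\tr_Z^r$ is the right partial trace. Indeed, on taking module traces one sees that the mates of $\iota_b$ and $\pi_b$ are dual bases up to the factor $m_j/m_i$, so they give a decomposition of $\id_{Z^*\ot M_j}$.

All these data are defined over a number field \cite{ENO}. Fix a prime $p$ and an embedding $\ol\BQ\subset\ol\BQ_p$. Let $\BK\supset\ol\BQ_p$ be an algebraically closed, spherically complete valued field with $|\BK^\times|=\mathbb R_{>0}$. Let $\OO$ be its valuation ring and $\mm$ the maximal ideal. From now on we regard $\CC$, $\ZZ$ and $\MM$ as categories over $\BK$.

Norms are ultrametric. A finite-dimensional normed $\BK$-space has an orthonormal basis, its subspaces have orthogonal complements, and the closed unit balls of norms are exactly the \emph{lattices}, that is, the finitely generated spanning $\OO$-submodules. A spanning $\OO$-submodule $L$ defines the seminorm $\inf\{|c|: x\in cL\}$, called its gauge. A tensor product is normed so that products of orthonormal bases are orthonormal. We write $\len$ for the usual additive length of $\OO$-modules, with $\len(\OO/c\OO)=-\log|c|$.

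Let $\partial\colon\OO\to\Omega=\Omega_{\OO/\BZ_p}$ be the universal derivation.

\begin{lem}\label{l:fontaine}
Let $c\in\ol\BZ_p$, and let $\zeta$ be a root of unity of order divisible by $p^k$. If $c\,\partial\zeta=0$ in $\Omega$, then $(1-\zeta_p)c\in p^k\ol\BZ_p$.
\end{lem}
\begin{proof}
The relation already holds in the differentials of a finitely generated $\ol\BZ_p$-subalgebra of $\OO$. This subalgebra retracts onto $\ol\BZ_p$, by model completeness of algebraically closed valued fields \cite{Rob}. So the relation holds in $\Omega_{\ol\BZ_p/\BZ_p}$. There the differential of a root of unity of order prime to $p$ is zero, and that of a root of order $p^j>1$ has annihilator $p^j(1-\zeta_p)^{-1}\ol\BZ_p$ \cite[Th\'eor\`eme 1]{Fon}.
\end{proof}

An \emph{$n$-valued holomorphic $1$-form} on a complex manifold is an unordered $n$-tuple of cotangent vectors at each point, whose power sums are holomorphic symmetric differentials. The next theorem summarizes the part of the theory of pluriharmonic maps to buildings that we need \cite{GS,Kat,Eys}; see also \cite{BBT,DM} for uniqueness and functoriality. The form in question is the $(1,0)$-derivative of an equivariant pluriharmonic map to the building of norms.

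\begin{thm}\label{t:harm}
Let $\mathcal V$ be a local system of rank $n$, over a finite extension of $\BQ_p$, on a connected smooth complex projective variety. Its semisimplification determines an $n$-valued holomorphic $1$-form. This assignment is compatible with direct sums and with pull-back along morphisms of smooth projective varieties. If the form is zero, the semisimplification has bounded monodromy, so all monodromy eigenvalues of $\mathcal V$ are integral.
\end{thm}

\begin{rem}\label{r:open}
Suppose that $\mathcal V$ is only given on the complement of a normal crossing divisor, and has finite monodromy around its components. By Selberg's lemma, the monodromy group becomes torsion-free on a finite \'etale Galois cover. Then $\mathcal V$ extends to a smooth projective compactification of that cover. By functoriality, the resulting form descends to the original open variety and does not depend on the choices.
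\end{rem}

\section{Integrality of link invariants}\label{s:links}

In this section we bound the $p$-adic size of the invariants that $\ZZ$ assigns to ribbon graphs. The bound depends on the number of coupons, but not on the number of crossings.

\begin{prop}\label{p:links}
The invariant of a framed oriented link colored by simple objects of $\ZZ$ lies in $\OO$.
\end{prop}
\begin{proof}
For $Y_0,\dots,Y_n\in\ZZ$ and a simple $V\in\ZZ$, the pure braid group acts on $\ZZ(V,Y_0\ot\cdots\ot Y_n)$. This gives a local system $\mathcal V_V$, over a fixed $p$-adic field, on the space of distinct points $z_0,\dots,z_n\in\BC$. A boundary divisor of the Fulton-MacPherson compactification records that some points collide or go to $\infty$. The monodromy around it is a product of commuting twists and inverse twists, so Remark \ref{r:open} applies. Fix $k\ge1$ and put
\[
 F(Y_0;Y_1,\dots,Y_n)=\frac1{\prod_{j}\FP(Y_j)}\sum_V\FP(V)\sum_\omega\omega(\partial/\partial z_0)^k,
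\]
where $\omega$ runs through the branches of the form of $\mathcal V_V$. The forms are invariant under $z\mapsto az+b$. Hence $F$ is a holomorphic function of the variables $w_j=(z_0-z_j)^{-1}$, homogeneous of degree $k$, defined off the hyperplanes $w_j=0$ and $w_i=w_j$. It is symmetric in the pairs $(Y_j,w_j)$.

Consider a general point of a divisor $z_i=z_j$ or $z_j=\infty$, with $i,j\geq1$. Near it, the cover of Remark \ref{r:open} extracts a root of the equation of the divisor, which does not involve $z_0$. So $\partial/\partial z_0$ lifts to a holomorphic vector field, and $F$ stays bounded. Therefore $F$ extends to $\BC^n$, and it is a homogeneous polynomial of degree $k$ in $w$.

By functoriality, the value of $F$ on such a divisor is computed from the restriction of the extended local system to the $z_0$-line inside the divisor. Up to a twist by the finite monodromy around the divisor, which disappears on a finite cover, this restriction is the local system obtained by tensoring the colors of the merged points. Since $\sum_V\FP(V)\,V\ot Y_n^*=\FP(Y_n)\sum_V\FP(V)V$, we get
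\begin{align}
 F(Y_0;Y_1,Y_2,\dots)(w_1,w_1,w_3,\dots)&=F(Y_0;Y_1\ot Y_2,\dots)(w_1,w_3,\dots),\label{eq:merge}\\
 F(Y_0;Y_1,\dots,Y_n)(w_1,\dots,w_{n-1},0)&=F(Y_0;Y_1,\dots,Y_{n-1})(w_1,\dots,w_{n-1}).\label{eq:forget}
\end{align}

Now fix the $Y_j$ and $w_j$, and let $f(t)=F(Y_0;Y_1^{\ot t},\dots,Y_n^{\ot t})(w)$ for $t\geq1$. By \eqref{eq:merge}, this is the value of the polynomial attached to $t$ copies of the list $(Y_j,w_j)_{j\geq 1}$. Each of its monomials involves between $1$ and $k$ of the copies. By \eqref{eq:forget} and symmetry, the monomials involving exactly a given set of $l$ copies add up to a number $c_l$ that depends only on $l$. Hence $f(t)=\sum_{l=1}^k\binom tl c_l$.

On the other hand, $f(t)$ is a convex combination of the finitely many numbers $F(Y_0;V_1,\dots,V_n)(w)$ with all $V_j$ simple. So $f$ is a bounded polynomial without constant term, and $f(1)=0$. This holds for all $k$, and the weights $\FP(V)$ are positive, so every branch vanishes on $\partial/\partial z_0$. Any point can play the role of $z_0$, so the forms are zero.

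By Theorem \ref{t:harm}, pure braids have integral eigenvalues. The same then holds for every color-preserving braid $\beta$, as it has a pure power. Up to a root of unity for the framing, the closure of $\beta$ has invariant $\sum_Vd(V)\Tr(\beta\mid\mathcal V_V)\in\OO$.
\end{proof}

\begin{prop}\label{p:graphs}
For every finite set $S$ of morphisms of $\ZZ$ there is a constant $C$ such that each closed ribbon graph with $k$ coupons, all labeled from $S$, has invariant of absolute value at most $C^k$.
\end{prop}
\begin{proof}
We may assume that the strands have simple colors and that $S$ consists of bases of the spaces $W_{ij}^l=\ZZ(X_l,X_i\ot X_j)$, with $X_i,X_j\neq I$, and of their duals $\ZZ(X_i\ot X_j,X_l)$. Let $\Gamma=\prod GL(W_{ij}^l)$. A ribbon graph with unlabeled trivalent vertices defines a multilinear form, that is, a mixed tensor in the $W_{ij}^l$. Call it a \emph{graph tensor}. To contract two dual slots, move the two vertices opposite each other and apply \eqref{eq:kirby}. The result is a combination, with bounded coefficients, of graph tensors with two vertices fewer. So Proposition \ref{p:links} gives a constant $C_0$ such that
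\begin{equation}\label{eq:contract}
 \text{a complete contraction of graph tensors with $k$ slots in all has absolute value}\le C_0^k.
\end{equation}

Let $x$ be the tuple of associativity and braiding matrices of $\ZZ$ and their inverses. Its components are multiples of graph tensors. Its stabilizer $G\subset\Gamma$ consists of the braided monoidal structures on the identity functor, so $G$ fixes all graph tensors. Let $T\subset G$ be the torus acting on $W_{ij}^l$ by the scalars $t_it_j/t_l$.

Every point of the closure of $\Gamma x$ satisfies the pentagon and hexagon equations. It also defines a rigid category, because the zigzag entry of the associator times the corresponding entry of its inverse is $\Gamma$-invariant and nonzero. By the vanishing of the second Davydov-Yetter cohomology \cite[Theorem 2.27]{ENO}, the stabilizer of each such point has identity component $T$. All orbits in the closure thus have the same dimension. Hence $\Gamma x$ is closed, and $G/T$ is finite.

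A $G$-invariant mixed tensor defines an equivariant regular map on $\Gamma x$. As $\Gamma$ is reductive, this map extends to an equivariant polynomial map on the ambient space. By the first fundamental theorem of invariant theory, the tensor is a combination of contractions of components of $x$ and of identity tensors. Therefore \emph{every $G$-invariant mixed tensor is a linear combination of graph tensors}.

Now let $\tau$ be a graph tensor and $v_1,\dots,v_k\in S$. Each $v_i$ is a weight vector for $T$, and $\tau(v_1,\dots,v_k)=0$ unless the weights sum to zero. In that case, by Gordan's lemma, we can regroup $v_1\ot\cdots\ot v_k$ as $u_1\ot\cdots\ot u_l$, where $l\le k$ and the $u_j$ belong to a fixed finite set of $T$-invariant tensors. The regular representation of $G/T$ is a summand of $\BK[\Gamma]$, hence of a finite sum of mixed tensor spaces. So there are $T$-invariant vectors $y$ in this sum and $y^*$ in its dual such that $\langle y^*,gy\rangle$ is $1$ for $g\in T$ and $0$ for the other $g\in G$. We have
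\[
 \tau(u_1\ot\cdots\ot u_l)=\frac1{[G:T]}\,\tau\Big(\sum_{g\in G/T}gu_1\ot\cdots\ot gu_l\Big),
\]
and the last sum is the cyclic contraction of the tensors $\sum_g gy^*\ot gu_j\ot gy$. These are $G$-invariant and range over a finite set. Expanding them in graph tensors and applying \eqref{eq:contract} proves the claim.
\end{proof}

\section{A norm on a spherical fusion category}\label{s:norm}

In this section we norm the morphism spaces of $\CC$ and compare the norm with its dual under the trace pairing.

A \emph{word} is a formal tensor product of objects $X_l$ and $X_l^*$, regarded as an object of $\CC$. A \emph{tangle} is a morphism built from identities, duality morphisms, and braidings of $\ZZ$ and their inverses. A family of seminorms on the spaces $\CC(Y,Y')$, for words $Y,Y'$, is \emph{admissible} if it is submultiplicative for $\circ$ and $\ot$, tangles have seminorm at most $1$, and $\|\id_I\|=1$. We extend it to finite direct sums of words by taking the maximum over matrix entries. A morphism of seminorm at most $1$ is a \emph{contraction}. Moving a tensor factor between source and target by duality, which we call \emph{bending}, is isometric.

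For $v\in\CC(I,Y)$, naturality gives $\id_{Y'}\ot v=e_{Y'}(Y)^{-1}(v\ot\id_{Y'})$. So coupons with source $I$ can be pulled to the start of any closed diagram at the expense of a tangle. Likewise, the factors of $v_1\ot\cdots\ot v_k$ can be permuted by a braid that does not depend on the $v_i$.

\begin{lem}
There is a minimal admissible family of seminorms.
\end{lem}
\begin{proof}
Every simple object of $\CC$ occurs in some $X_l$. Hence all morphisms between words are generated by those between words of length at most two. After bending, we obtain a finite set $S$ of morphisms with source $I$ which generates them together with the tangles. A closed diagram in these generators has the form $\tau(v_1\ot\cdots\ot v_k)$, with $\tau$ a tangle and $v_i\in S$.

Let $A\in\ZZ$ be the image of $I$ under the left adjoint of the forgetful functor, with unit $\eta\in\CC(I,A)$. Write $v_i=\tilde v_i\eta$, $\eta\ot\eta=\Delta\eta$ and $\id_I=\epsilon\eta$, with $\tilde v_i$, $\Delta$, $\epsilon$ in $\ZZ$. Choose $u\in\ZZ(I,A)$ with $\epsilon u=1$. Since $\ZZ(A,I)=\BK\epsilon$, the diagram has the value $\tau(\tilde v_1\ot\cdots\ot\tilde v_k)\Delta^{(k)}u$, where $\Delta^{(k)}\colon A\to A^{\ot k}$ is the iterate of $\Delta$. By Proposition \ref{p:graphs}, we can rescale $S$ so that all these values lie in $\OO$. The gauge of the $\OO$-span of all diagrams is then admissible. The infimum of a chain of admissible families is admissible, so Zorn's lemma applies.
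\end{proof}

Fix a minimal family $\|\cdot\|$, and put
\[
 \|f\|_*=\sup\{|\tr(gf)|:\|g\|\le1\}.
\]
We have $|\tr(gf)|\le\|g\|\|f\|$, and the trace pairing is nondegenerate. So $\|\cdot\|$ is a norm and $\|f\|_*\le\|f\|$. Composing with a contraction does not increase $\|\cdot\|_*$. Neither does tensoring with an identity, since partial traces do not increase $\|\cdot\|$.

\begin{lem}\label{l:cross}
The map $\CC(I,Y)\ot\CC(I,Y')\to\CC(I,Y\ot Y')$ is isometric. Equivalently, the composition map $\CC(I,Z)\ot\CC(Y,I)\to\CC(Y,Z)$ is isometric.
\end{lem}
\begin{proof}
We first show that every $v\in\CC(I,Y)$ satisfies
\begin{equation}\label{eq:spectral}
 \|v\|=\sup_k\|v^{\ot k}\|_*^{1/k}.
\end{equation}
The inequality $\ge$ is clear. Suppose that the supremum is at most $1$. A closed diagram made of $v$ and contractions equals $\phi\, v^{\ot k}$ with $\|\phi\|\le1$, so it lies in $\OO$. Adjoining $v$ to the contractions therefore gives an admissible family, and $\|v\|\le1$ by minimality. This proves \eqref{eq:spectral}. Since $\|v\ot w\|_*\ge\|v\|_*\|w\|_*$ and factors can be permuted isometrically, it follows that $\|v\ot w\|=\|v\|\|w\|$.

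Next let $v,w\in\CC(I,Y)$ be orthonormal, and put $\eta=\|v\ot w-w\ot v\|$. We claim that $\eta=1$. Suppose that $\eta<1$, and let $\phi\colon Y^{\ot k}\to I$ be a contraction. Let $x$ run through the $2^k$ tensor monomials in $v$ and $w$, let $x'$ be $x$ with $v$ and $w$ interchanged, and put $\mu=\max_x|\phi x|$. Applying a braid and then $\phi\ot\id$ to $(v\ot w-w\ot v)^{\ot k}$ gives
\[
 z=\sum_x\pm(\phi x)\,x',\qquad \|z\|\le\eta^k.
\]
Assume first that $\mu=|\phi v^{\ot k}|>0$. As a polynomial in commuting variables, the sum factors as $(\phi v^{\ot k})\prod_j(w-c_jv)$ with $c_j\in\OO$. Reordering a monomial changes it by at most $\eta$ in norm. So $z$ is within $\eta\mu$ of $(\phi v^{\ot k})\bigotimes_j(w-c_jv)$, which has norm $\mu$. Hence $\mu=\|z\|\le\eta^k$.

In general, one of $v,w$ fills at least $k/2$ places of a monomial attaining $\mu$. Insert the other one into $\phi$ at the remaining places, and apply the case just treated. This gives $\mu\le\eta^{k/2}$. By \eqref{eq:spectral} we get $\|v\|\le\eta^{1/2}<1$, a contradiction.

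Finally let $v_1,\dots,v_t\in\CC(I,Y)$ be orthonormal. The contraction $v_1\ot\id_Y-\id_Y\ot v_1$ kills $v_1$, and by the claim it is isometric on the span of $v_2,\dots,v_t$. Iterating, we find a contraction $h$ with $hv_i=0$ for $i<t$ and $\|hv_t\|=1$. Thus $\|\sum_i v_i\ot w_i\|\ge\|hv_t\ot w_t\|=\|w_t\|$, and the same holds for every index.
\end{proof}

\begin{lem}\label{l:lift}
The number $\alpha=\inf_{f\ne0}\|f\|_*/\|f\|$ is positive. If $f\colon Y\to I^{\oplus t}$ has orthonormal components, then every $g\colon Z\to I^{\oplus t}$ can be written as $g=fh$ with $\|h\|_*=\|g\|_*$, and hence with $\|h\|\le\|g\|_*/\alpha$.
\end{lem}
\begin{proof}
Let $\Pi_Y$ be the projection of $Y$ onto its $I$-isotypic part in $\CC$. Then $\Pi_Y=\sum_{l,b}\iota_b\Pi_{X_l}\pi_b$, where $\iota_b$ and $\pi_b$ are dual bases of $\ZZ(X_l,Y)$ and $\ZZ(Y,X_l)$. For fixed $l$, the sum over $b$ is $d(X_l)$ times a partial trace of the composite of $\id_Y\ot\Pi_{X_l}^*$ with the projection \eqref{eq:kirby} for $Y\ot X_l^*$. So $\|\Pi_Y\|\le C$ for a constant $C$ independent of $Y$.

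Let $v_b$ be an orthonormal basis of $\CC(I,Y)$, with dual basis $v^b$ of $\CC(Y,I)$. Then $\Pi_Y=\sum_b v_bv^b$, and Lemma \ref{l:cross} gives $\|v^b\|\le C$. Therefore $\|v\|=\max_b|v^bv|\le C\|v\|_*$ for all $v\in\CC(I,Y)$. By bending, $\alpha\geq 1/C$.

For the second statement, $u\mapsto uf$ is an isometry $\CC(I^{\oplus t},Z)\to\CC(Y,Z)$ by Lemma \ref{l:cross}. Its transpose under the trace pairing is $h\mapsto fh$, so the Hahn-Banach theorem gives $h$.
\end{proof}

Fix $a\in\OO$ with $|a|=\alpha$, and put $X=I\oplus\bigoplus_l(X_l\oplus X_l^*)$. Let $U_m$ be the unit ball of $\CC(X^{\ot m},I)$ and $n_m$ its rank. Let $J_m\subset U_m$ be the lattice defined by $\|g\|_*\le\alpha$.

\begin{lem}\label{l:dense}
We have $\len(U_m/J_m)=o(n_m)$.
\end{lem}
\begin{proof}
Let $\e>0$. Choose $f\colon X^{\ot l}\to I$ with $\|f\|=1$ and $\|f\|_*\le\alpha e^\e$. By Lemma \ref{l:lift}, $f=fu$ with $\|u\|_*\le\alpha e^{\e}$. After rescaling, $u\in\End(X^{\ot l})$ satisfies $\|u\|_*\le\alpha$ and has an eigenvalue $\lambda$ with $|\lambda|=e^{-\e}$.

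Let $u_1,\dots,u_q$, with $q=\lfloor m/l\rfloor$, be copies of $u$ acting on disjoint blocks of $X^{\ot m}$. Put $y=t_0a+\sum_j t_ju_j$ with $t_j\in\OO$. Then $\|y\|_*\le\alpha$, so $U_my\subset J_m$. The eigenvalues of $y$ have the form $t_0a+\sum_j t_j\lambda_j$, where the $\lambda_j$ are eigenvalues of $u$. As $\OO/\mm$ is infinite, we can choose the $t_j$ so that each of these has absolute value $\max(\alpha,|\lambda_1|,\dots,|\lambda_q|)$.

This value is at least $e^{-\e}$, except on the summand of $X^{\ot m}$ on which no $u_j$ has the eigenvalue $\lambda$. That summand has Frobenius-Perron dimension at most $(1-\FP(X)^{-l})^q\FP(X)^m$, which is $o(n_m)$ by \eqref{eq:FP}. Taking the determinant of $y$ on $U_m$ gives $\len(U_m/J_m)\le\e n_m+o(n_m)$.
\end{proof}

\section{Projective objects}\label{s:proj}

In this section we adjoin an object on which the infimum $\alpha$ is attained. We then show that the resulting $\OO$-linear category has finitely many indecomposable projective objects.

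An \emph{extension} is a morphism $\iota\colon I\to N$ of $\CC$, together with seminorms on the spaces $\CC(Y,N)$ for all sums of words $Y$, such that
\[
 \|xf\|\le\|x\|\|f\|\quad\text{for all }x,f,\qquad \|\iota g\|=\|g\|\quad\text{for all }g\in\CC(Y,I).
\]
It is \emph{tight} if the seminorms are norms and no smaller family has these two properties. For example, $I$ itself is tight. Every extension maps contractively onto a tight one: lower the seminorms by Zorn's lemma, and divide by the null vectors, which form a subobject by semisimplicity. A contractive map from a tight extension to another extension, compatible with $\iota$, is isometric, as one sees by pulling back the seminorms.

\begin{lem}\label{l:tight}
If $N$ is tight, then $\dim\CC(Y,N)\le\FP(Y)$ for every sum of words $Y$.
\end{lem}
\begin{proof}
Call $x\in\CC(Z,N)$ \emph{special} if $\|x-\iota g\|\le1$ for some $g$. If $\|x\|>1$, there is a contraction $h$ such that $xh$ is special and $\|xh\|>1$. Otherwise, adjoining all the $xh$ to the unit balls and taking gauges would lower the seminorms and keep $\iota$ isometric.

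Let $t=\dim\CC(Y,N)$, and let $U$ be the functor of unit balls in $\CC(-,Y)$. For a subquotient $L$ of $U/pU$, let $\ell(L)$ be the limit of $\len L(X^{\ot m})/n_m$ along a fixed free ultrafilter. Then $\ell$ is additive, and $\ell(U/pU)=-\FP(Y)\log|p|$ by \eqref{eq:FP}. A subfunctor $L$ with $pU\subset L\subset U$ defines a norm
\[
 \|x\|_L=\sup\{\|xy\|: y\in L(Z),\ Z\text{ a sum of words}\}
\]
on $\CC(Y,N)$. Let $\nu(L)$ be the colength of its unit ball in that of $\|\cdot\|_{pU}$. Thus $\nu(U)=-t\log|p|$.

Consider the $L$ with $\nu(L)\le\ell(L/pU)$, for instance $pU$. They are closed under unions of chains. Indeed, $L\subset L'$ implies $\|\cdot\|_{L}\le\|\cdot\|_{L'}\le e^{\nu(L')-\nu(L)}\|\cdot\|_L$, so $\nu$ is continuous along chains. Take a maximal such $L$. It suffices to prove that $\|\cdot\|_L=\|\cdot\|_U$, since then $\nu(U)=\nu(L)\le\ell(U/pU)$.

Suppose not, and let $x_1,\dots,x_t$ be an orthonormal basis for $\|\cdot\|_L$. There is $y\in U(Z)$ with $\max_i\|x_iy\|>1$. Applying the first paragraph for $i=1,\dots,t$ in turn, we can keep this inequality and make every $x_iy$ special, say $\|x_iy-\iota g_i\|\le1$. After a change of basis in $GL_t(\OO)$, the nonzero $g_i$ have the form $c_if_i$ with the $f_i$ orthonormal. The set $S=\{i:\|g_i\|>1\}$ is not empty. Let $L'$ be generated by $L$ and $y$. Then $\|x\|_{L'}=\max(\|x\|_L,\|xy\|)$, and so
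\[
 \nu(L')-\nu(L)=\sum_{i\in S}\log|c_i|>0.
\]
If $h\colon X^{\ot m}\to Z$ is a contraction with $yh\in L$, then $\|c_if_ih\|\le1$. So $yh\mapsto(f_ih)_{i\in S}$ defines a map
\[
 (L'/L)(X^{\ot m})\longrightarrow\bigoplus_{i\in S}U_m/c_i^{-1}U_m .
\]
By Lemma \ref{l:lift}, its image contains that of $\bigoplus_{i\in S} J_m$. Lemma \ref{l:dense} now gives $\ell(L'/L)\ge\sum_{i\in S}\log|c_i|$. This contradicts the maximality of $L$.
\end{proof}

By this lemma, we can fix a tight extension $N$ for which $n=\dim\CC(X,N)$ is maximal.

\begin{lem}\label{l:retract}
There are words $Y_j$ and morphisms $q_j\colon N\to Y_j$ and $\pi_j\colon Y_j\to N$ with $\pi_jq_j=\id_N$ and $\limsup_{j,k\to\infty}\|q_j\pi_k\|_*\le\alpha$.
\end{lem}
\begin{proof}
Let $\e>0$, and choose $v\colon I\to Y$ with $\|v\|=1$ and $\|v\|_*\le\alpha e^\e$. By Lemma \ref{l:cross}, $v$ is an extension. So is the pushout of $\iota$ and $v$, with the quotient norm. Map the pushout onto a tight extension $N'$. The map $N\to N'$ is isometric, hence an isomorphism by the maximality of $n$. We obtain $\pi\colon Y\to N$ with $\pi v=\iota$ and $\|\pi\|\le1$.

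Extend the functional $\iota g\mapsto\tr(vg)$ from $\iota\,\CC(Y,I)$ to $\CC(Y,N)$ without changing its norm. The extension is $x\mapsto\tr(qx)$ for some $q\colon N\to Y$. Then $q\iota=v$, and $\|qx\|_*\le\alpha e^\e\|x\|$ for all $x\in\CC(Z,N)$ and all $Z$. So $w=\pi q$ satisfies $w\iota=\iota$ and has operator norm at most $e^\e$.

Consider the space of endomorphisms $r$ of $N$ of finite operator norm with $r\iota=0$. It is finite-dimensional and does not depend on $\e$. If $\|r\|\le1$ and $c\in\OO$, then $1+cr$ is isometric by tightness. So all eigenvalues of $r$ lie in $\mm$. The non-leading coefficients of the characteristic polynomial of $r$ on $\CC(X,N)$ are thus polynomial functions which map the unit ball into $\mm$. Since $\OO/\mm$ is infinite, their own coefficients in an orthonormal basis lie in $\mm$. Hence there is $\kappa<1$ such that every $r$ in this space has spectral radius at most $\kappa\|r\|$.

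Apply this to $r=w-1$. If $\kappa e^\e<1$, the eigenvalues of $w$ are units, and $\|w^{-1}\|\le e^{n\e}$ by the Cayley-Hamilton theorem. Now replace $\pi$ by $w^{-1}\pi$ and let $\e\to0$.
\end{proof}

We now allow $N$ and $N^*$ as further letters. For a morphism $f$ between the new words, let $f_j$ be the morphism between old words obtained by inserting $q_j$, $\pi_j$ or their duals at each new letter. We have $(fg)_j=f_jg_j$ and $(f\ot g)_j=f_j\ot g_j$, and traces are preserved. One passes from $f_k$ to $f_j$ by composing with $q_j\pi_k$, $q_k\pi_j$ and their duals, whose norms are at most $1+o(1)$. Hence $\|f\|=\lim_j\|f_j\|$ exists, and on each morphism space the ratio $\|f_j\|/\|f\|$ tends to $1$ uniformly. For the same reason $\|f\|_*=\lim_j\|f_j\|_*$.

It follows that the new norms are submultiplicative, and that Lemmas \ref{l:cross} and \ref{l:lift} still hold with the same $\alpha$. Duality morphisms and the half-braidings $e_{X_l}(-)^{\pm1}$ are still contractions. Moreover $\|\id_N\|_*\le\alpha$.

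Let $\CO$ be the idempotent completion of the category whose objects are the sums of the new words and whose morphisms are the contractions. It is a spherical $\OO$-linear category whose morphism modules are lattices in those of $\CC$. It is Krull-Schmidt because $\OO$ is henselian. Call $Q\in\CO$ \emph{projective} if $\|\id_Q\|_*\le\alpha$. The projective objects are closed under sums, summands, duals, and tensoring on either side with any object.

\begin{prop}\label{p:proj}
Let $Q,Y\in\CO$, with $Q$ projective.
\begin{enumerate}
\item[(i)] The pairing $a^{-1}\tr\colon\CO(Q,Y)\times\CO(Y,Q)\to\OO$ is perfect.
\item[(ii)] If $f\colon Y\to I^{\oplus t}$ has orthonormal components, then $\id_Q\ot f$ and $f\ot\id_Q$ are split epimorphisms in $\CO$.
\item[(iii)] There are finitely many indecomposable projective objects $Q_i$. There are real numbers $\rho_i>0$ such that $R=\sum_i\rho_iQ_i$ satisfies $\FP(R)=1$ and $Y\ot R=\FP(Y)R$ for all $Y$, in the real split Grothendieck ring of $\CO$.
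\end{enumerate}
\end{prop}
\begin{proof}
If $f$ has source or target $Q$, then $\alpha\|f\|\le\|f\|_*\le\|\id_Q\|_*\|f\|\le\alpha\|f\|$. This gives (i). For (ii), bend the identity of $Q^{\oplus t}$ into a morphism with target $I^{\oplus t}$, and lift it by Lemma \ref{l:lift}.

For (iii), put $G=X\oplus N\oplus N^*$. Define a Markov chain on the countable set of indecomposable projective objects by
\[
 \Pr(Q,Q')=\frac{[Q\ot G:Q']\,\FP(Q')}{\FP(Q)\FP(G)},
\]
where the bracket is the multiplicity as a direct summand. The chain is aperiodic, as $G$ contains $I$. It is irreducible, since $Q'$ is a summand of $Q\ot Q^*\ot Q'$ by (ii). So the $m$-step probabilities $\Pr^m(Q,Q')$ have limits $\pi(Q')$ that do not depend on $Q$, and these limits sum to at most $1$. By (ii) and \eqref{eq:FP},
\[
 {\Pr}^m(Q,Q)\ge\frac{\dim\CC(G^{\ot m},I)}{\FP(G)^m}\longrightarrow\frac1{\FP(\CC)} .
\]
Hence there are at most $\FP(\CC)$ states. Put $\rho_i=\pi(Q_i)/\FP(Q_i)$. Up to a scalar, $R$ is the only combination of the $Q_i$ with $R\ot G=\FP(G)R$. Since $Y\ot R$ is another one, $Y\ot R=\FP(Y)R$.
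\end{proof}

Put $P=\bigoplus_iQ_i$ and $E=\CO(P,P)$. The object $P$ contains every simple object of $\CC$, because $X\ot N$ does.

\section{Orders in a module category}\label{s:orders}

In this section we represent the projective objects of $\CO$ by projective bimodules over a symmetric $\OO$-algebra attached to $\MM$.

Fix a nonzero $M\in\MM$. An \emph{order} $\BB$ is a family of lattices $\BB(Q,Q')\subset\MM(Q\ot M,Q'\ot M)$, for projective $Q,Q'$, which contains $\CO(Q,Q')\ot\id_M$, is closed under composition, and is \emph{stable}, that is, closed under $f\mapsto\id_Y\ot f$ for projective $Y$. It is determined by the algebra $B=\BB(P,P)$. We call $\BB$ \emph{reduced} if $\BB/\mm\BB$ has no nonzero nilpotent stable ideal.

\begin{lem}\label{l:reduced}
There is a reduced order in $\MM$. For $\MM=\CC$ and $M=I$, the order $\CO$ is reduced.
\end{lem}
\begin{proof}
Let $A$ be the internal endomorphism object of $M$, so that $\MM(Q\ot M,Q'\ot M)=\CC(Q,Q'\ot A)$. Embed $A$ in a projective object $Q_0$, and let $L(Q,Q')$ be the intersection of this space with $\CO(Q,Q'\ot Q_0)$. The family $L$ is stable and closed under composition with $\CO$. So $\CO+cL$ is an order for small $c\neq0$. Any larger order has integral traces, so it lies in the dual lattice of this one. By Zorn's lemma there is a maximal order $\BB$; as an upper bound for a chain, take the closed unit balls of the gauge of its union.

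Suppose that $\BB/\mm\BB$ has a nonzero stable ideal whose $n$-th power is zero. Lift a basis of its $(P,P)$ component to $B$. Only finitely many congruences are involved, so there is a nonzero $c\in\mm$ such that the lifts and $cB$ span a stable ideal $J$ with $J^n\subset cB$. Then $\sum_{j=0}^{n-1}c^{-j/n}J^j$ defines a larger order, a contradiction.

Finally, let $r\colon Q\to Q'$ be a morphism of norm $1$ between projective objects of $\CO$. Bend it to $f\colon Q'^*\ot Q\to I$. The morphism $\id_P\ot f$ lies in the stable ideal generated by $r$, and it splits by Proposition \ref{p:proj}(ii). So this ideal contains $\id_P$.
\end{proof}

For projective $Y$, let $N_Y=\BB(P,Y\ot P)$. This is a $B$-bimodule, with $b$ acting on the left through $\id_Y\ot b$. It is projective as a right module, and also as a left module because $N_Y\cong\BB(Y^*\ot P,P)$. Composition gives $N_Y\ot_BN_{Y'}\cong N_{Y'\ot Y}$. The proof of (i) below follows the method of \cite{KMMZ}.

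\begin{prop}\label{p:order}
Let $\BB$ be a reduced order.
\begin{enumerate}
\item[(i)] For projective $Y$, the bimodule $N_Y$ is projective over $B\ot_\OO B^{\rm op}$.
\item[(ii)] There is $s\in\OO$ such that $(b,b')\mapsto s^{-1}\tr_\MM(bb')$ is a perfect $\OO$-valued pairing on $B$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\ol B=B/\mm B$. For a finite-dimensional right $\ol B$-module $L$, write $Y\ot L=L\ot_BN_Y$. This functor is exact and preserves projective modules. Projective $\ol B$-modules lift to $B$, and so define objects of $\MM$. They thus have a positive Frobenius-Perron dimension with $\FP(Y\ot L)=\FP(Y)\FP(L)$.

(i) For any $L$, let $g(L)$ be the Frobenius-Perron dimension of its projective cover. Then $g(Y\ot L)\le\FP(Y)g(L)$. On the other hand, $Y\ot R=\FP(Y)R$ gives
\[
 \sum_i\rho_i\,g(Y\ot Q_i\ot L)=\FP(Y)\sum_i\rho_i\,g(Q_i\ot L).
\]
So equality holds term by term, and $Y\ot-$ takes the projective cover of $Q_i\ot L$ to a projective cover. Let $r$ be a minimal projective presentation of $Q_i\ot L$. Then $r$ and all the $\id_Y\ot r$ lie in the radical. The stable ideal they generate is nilpotent, so $r=0$. Thus $Y\ot L$ is projective for all projective $Y$ and all $L$.

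For a simple right module $L$ and a simple left module $L'$, we get
\[
 \Tor_1^{\ol B\ot\ol B^{\rm op}}(N_Y/\mm N_Y,\,L'\ot L)=\Tor_1^{\ol B}(Y\ot L,\,L')=0 .
\]
Since $\OO/\mm$ is algebraically closed, every simple bimodule has the form $L'\ot L$. Hence $N_Y/\mm N_Y$ is a projective bimodule, and so is the lattice $N_Y$.

(ii) For indecomposable projective $\ol B$-modules, write $L\to L'$ if $L'$ is a summand of $P\ot L$. By Proposition \ref{p:proj}(ii), a morphism $P\to I$ of norm $1$ induces a surjection $P\ot L\to L$ for every module $L$. So, in the basis $L/\FP(L)$, the element $R$ acts by a stochastic matrix with positive diagonal. This matrix is idempotent, so all states are recurrent, and $\to$ is an equivalence relation.

If $f\colon L\to L'$ is a nonzero map, then $P\ot\operatorname{im}f$ is nonzero and projective, and $P\ot\operatorname{coker}f$ is projective. So $P\ot L$ and $P\ot L'$ have a common summand, and $L$ is equivalent to $L'$. Since $\MM$ is indecomposable, $\Hom(P\ot L,L')\neq0$ for all $L,L'$. Hence there is just one class. A nonzero stable ideal of $\BB/\mm\BB$ is not nilpotent, so it contains some $\id_L$. It therefore contains all of them.

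The dual lattices $\BB^\vee$ with respect to $\tr_\MM$ are closed under composition with $\BB$. They are stable, because left partial traces preserve $\BB$. Choose $s$ such that $s\BB^\vee$ is contained in $\BB$ but not in $\mm\BB$. Its image in $\BB/\mm\BB$ is a nonzero stable ideal, so $s\BB^\vee=\BB$ by Nakayama's lemma. Finally $s\in\OO$, because the $m_i$ are integral.
\end{proof}

\section{Differentiating morphisms}\label{s:conn}

In this section we use a reduced order in $\MM$ to differentiate the morphisms between tensor powers of $P$. We extend composition and the form $a^{-1}\tr$ linearly to coefficients in $\Omega$.

\begin{prop}\label{p:conn}
There are additive maps $D\colon\CO(P^{\ot k},P^{\ot l})\to\CO(P^{\ot k},P^{\ot l})\ot_\OO\Omega$, for $k,l\ge1$, with the following properties.
\begin{enumerate}
\item[(i)] $D(fg)=D(f)g+fD(g)$, $\;D(f\ot\id_P)=D(f)\ot\id_P$, and $D(\id_P\ot f)=\id_P\ot D(f)$.
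\item[(ii)] Let $\phi$ and $\vartheta$ be square matrices over $E$ with $\phi\vartheta=\vartheta\phi=\zeta\phi$, where $\zeta\in\OO$. Then, with $D$ applied entrywise,
\[
 (a^{-1}\tr)(\phi\,D\vartheta)=\dim(\MM)\tr(\phi)\,\partial\zeta .
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $\BB$ be a reduced order, with $s$ as in Proposition \ref{p:order}. Choose $B$-stable lattices $\Lambda_i\subset\MM(M_i,P\ot M)$, and put $\tilde B=\bigoplus_i\End_\OO(\Lambda_i)\supset B$. On $\tilde B$ we have $\tr_\MM=\sum_im_i\Tr_{\Lambda_i}$, which takes values in $\OO$. So $s\tilde B\subset B$ by Proposition \ref{p:order}(ii). The bimodule $\tilde N=\tilde BN_P\tilde B$ therefore satisfies $s^2\tilde N\subset N_P$. It has the form
\[
 \tilde N=\bigoplus_{i,j}\Lambda_i\ot N_{ij}\ot\Lambda_j^*,
\]
for lattices $N_{ij}\subset\MM(M_j,P\ot M_i)$. Choose bases of all $\Lambda_i$ and $N_{ij}$. Let $\nabla$ be the operator on $\tilde B$, on $\tilde N$ and on $\End(N_{ij})$ that applies $\partial$ to coordinates. Following $\nabla$ by the maps $s^2\colon\tilde B\to B$ and $s^2\colon\tilde N\to N_P$, we obtain
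\[
 D'\colon B\to B\ot\Omega,\qquad D'\colon N_P\to N_P\ot\Omega .
\]
These satisfy the Leibniz rule for the product of $B$ and for both actions on $N_P$. So $D'$ extends to the tensor powers of $N_P$ over $B$, which are the bimodules $N_{P^{\ot k}}$. For a bimodule map $f$ between two of them, $D'f=D'\circ f-f\circ D'$ is again a bimodule map. As its source is projective, $D'f$ lies in $\Hom_{B\text{-}B}(N_{P^{\ot k}},N_{P^{\ot l}})\ot\Omega$. By construction, $D'$ satisfies the rules in (i) for bimodule maps.

It remains to project back to $\CO$. Over $\BK$, a bimodule map $N_Y\to N_{Y'}$ is a natural transformation $\psi\colon Y\ot-\to Y'\ot-$ of functors on $\MM$. For $Y=Y'$ put
\[
 \sigma(\psi)=\sum_im_i\tr_\MM(\psi_{M_i})=\sum_{i,j}m_im_j\Tr\big(\psi\mid\MM(M_j,Y\ot M_i)\big).
\]
For $f\in\CC(Y,Y)$ we have $\sigma(f)=\dim(\MM)\tr(f)$. The second expression defines a cyclic trace on all bimodules, by using their multiplicity spaces. On the endomorphism of the free bimodule $B\ot B$ given by $b\ot b'$, it takes the value $\tr_\MM(b)\tr_\MM(b')\in s^2\OO$. Hence $s^{-2}\sigma$ is $\OO$-valued on the endomorphisms of every projective bimodule. By Proposition \ref{p:proj}(i), we can define $\OO$-linear maps $\Phi\colon\Hom_{B\text{-}B}(N_Y,N_{Y'})\to\CO(Y,Y')$ by
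\[
 a^{-1}\tr(g\,\Phi\psi)=s^{-2}\sigma(g\psi)\qquad\text{for all }g\in\CO(Y',Y).
\]
By cyclicity, $\Phi$ commutes with composition by morphisms of $\CO$ on either side. The defining property of the module trace gives $\Phi(\id_P\ot\psi)=\id_P\ot\Phi\psi$. The sliding identity \eqref{eq:slide} gives $\Phi(\psi_{P\ot-})=\Phi\psi\ot\id_P$. So $D=(\Phi\ot\id_\Omega)D'$ satisfies (i).

For $f,g\in E$, let $f_{ij}$ and $g_{ij}$ be the induced endomorphisms of $N_{ij}$. Write $(\nabla f_{ij})_{i,j}=\sum_b\psi_b\ot\omega_b$, with $\psi_b\in\bigoplus_{i,j}\End(N_{ij})$ and $\omega_b\in\Omega$. Each $s^2\psi_b$ is an endomorphism of $N_P$, and $D'f=\sum_b s^2\psi_b\ot\omega_b$. Hence
\[
 (a^{-1}\tr)(g\,Df)=\sum_b\sigma(g\psi_b)\,\omega_b=\sum_{i,j}m_im_j\Tr(g_{ij}\nabla f_{ij}).
\]
The same formula holds for matrices over $E$. Apply it to $g=\phi$ and $f=\vartheta$. A change of basis alters $\nabla\vartheta_{ij}$ by a commutator with $\vartheta_{ij}$. This does not affect the trace, because $\phi$ commutes with $\vartheta$. So we may choose bases of the lattices in which $\phi_{ij}$ and $\vartheta_{ij}$ are both triangular. Wherever $\phi_{ij}$ has a nonzero diagonal entry, $\vartheta_{ij}$ has the entry $\zeta$. The sum is therefore $\sigma(\phi)\,\partial\zeta$, which proves (ii).
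\end{proof}

\section{Bounds on the exponent}\label{s:bounds}

In this section we apply $D$ to an integral form of the tube algebra and obtain the main theorem. Up to conventions, the operator $\vartheta$ below is multiplication by the central element used in \cite[Section 3]{NS} and \cite{Mu}.

Let $\TT$ be the $\OO$-module generated by symbols $[g]$, linear in $g\in\CO(Q\ot P,P\ot Q)$ for projective $Q$, subject to
\begin{equation}\label{eq:coend}
 [g(b\ot\id_P)]=[(\id_P\ot b)g]\qquad(b\colon Q\to Q',\ g\colon Q'\ot P\to P\ot Q).
\end{equation}
Every projective object is a summand of a multiple of $P$. So we get the same module if we only use $Q=P$, or only $Q\in\{P,P\ot P\}$. Over $\BK$, the symbols make sense for all $Q\in\CC$. We make $\TT$ a right $E$-module by $[g]b=[g(\id_Q\ot b)]$, and we put
\[
 \vartheta[g]=[g\ot\id_P],
\]
where on the right $Q\ot P$ takes the place of $Q$. By \eqref{eq:coend}, $\vartheta$ is well defined and $E$-linear.

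\begin{lem}\label{l:tube}
The $E$-module $\TT$ is finitely generated and projective. For each simple object $Y$ of $\ZZ$ there is $\phi\in\End_E(\TT)$ with
\[
 \phi\vartheta=\vartheta\phi=\theta_Y\phi\qquad\text{and}\qquad\tr(\phi)=\dim(\CC).
\]
Here $\tr(\phi)$ is the pivotal trace of $\phi$, written as a matrix over $E$.
\end{lem}
\begin{proof}
Let $W=\CO(P\ot P,P\ot P)$, with the two actions of $E$ appearing in \eqref{eq:coend}, so that $\TT=W/[E,W]$. We have
\[
 W=\CO(P,P\ot P)\ot_EL,\qquad L=\CO(P\ot P,P).
\]
The first factor is a projective bimodule, by Lemma \ref{l:reduced} and Proposition \ref{p:order}(i). By bending, $L$ is projective for each of its two right actions. Hence $W$ is a projective bimodule. Replacing the first factor by $E\ot E$ turns $W/[E,W]$ into $L$. So $\TT$ is a summand of a multiple of $L$, and it is projective.

By Proposition \ref{p:proj}(i), choose $\beta\in\CO(P,Y)$ and $\gamma\in\CO(Y,P)$ with $\tr(\beta\gamma)=a$. Define an $E$-linear map
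\[
 u\colon\TT\to\CO(P,Y),\qquad u[g]=\tr_Q^\ell\big(e_Y(Q)(\beta\ot\id_Q)g\big),
\]
where $\tr^\ell_Q$ is the left partial trace. For $y=u[g]$, multiplicativity and naturality of $e_Y$ give
\[
 u\vartheta[g]=\tr_P^\ell\big(e_Y(P)(y\ot\id_P)\big)=\tr^\ell_Y\big(e_Y(Y)\big)\,y=\theta_Y\,y .
\]
Thus $u\vartheta=\theta_Yu$.

For $y\in\CO(P,Y)$ and $Q\in\CC$, put $\kappa_Q=(\gamma\ot\id_Q)e_Y(Q)^{-1}(\id_Q\ot y)$, and define
\[
 v(y)=\frac1a\sum_Vd(V)[\kappa_V]\in\TT\ot\BK,
\]
where $V$ runs through the simple objects of $\CC$. We claim that $v(y)\in\TT$. Let $x_b$ and $x^b$ be dual bases of $E$ for $a^{-1}\tr$. The central element $z=\sum_bx^bx_b$ acts on the $V$-isotypic part of $P$ by $a\dim\CC(V,P)/d(V)$. Since $\kappa_Q$ is natural in $Q$, we have $v(y)=[z^{-1}\kappa_P]$, and $\kappa_P\in W$ commutes with $E$. In the free bimodule $E\ot E$, the elements commuting with $E$ are the $\sum_bx_bx\ot x^b$ with $x\in E$. After multiplication by $z^{-1}$, such an element has class $x$ in $(E\ot E)/[E,E\ot E]=E$, which is integral. The claim follows, because $W$ is a summand of a free bimodule. Clearly $v$ is $E$-linear.

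Next, use \eqref{eq:coend} with $b=\id_V\ot y$, and the formula
\[
 e_Y(V)^{-1}\ot\id_Y=e_Y(V\ot Y)^{-1}\big(\id_V\ot e_Y(Y)\big).
\]
They give
\[
 \vartheta[\kappa_V]=\big[(\gamma\ot\id_{V\ot Y})\,e_Y(V\ot Y)^{-1}\big(\id_V\ot e_Y(Y)\big)(\id_{V\ot Y}\ot y)\big].
\]
Decompose $V\ot Y$ into simple objects $V'$, and sum over $V$ with weights $d(V)$. By the mirror image of \eqref{eq:slide} for $\MM=\CC$, the factor $\id_V\ot e_Y(Y)$ becomes $d(V')\id_{V'}\ot\theta_Y$. Hence $\vartheta v=\theta_Yv$.

Put $\phi=vu$. The map $uv$ is composition with the endomorphism
\[
 \frac1a\sum_Vd(V)\tr_V^\ell\big(e_Y(V)(\beta\gamma\ot\id_V)e_Y(V)^{-1}\big)
\]
of $Y$. Therefore $\tr(\phi)=a^{-1}\sum_Vd(V)^2\tr(\beta\gamma)=\dim(\CC)$.
\end{proof}

\begin{thm}\label{t:main}
Let $\CC$ be a spherical fusion category over $\BC$. Let $\MM$ be an indecomposable semisimple $\CC$-module category with a module trace for which the dimensions $m_i$ of the simple objects are algebraic integers, and put $\dim(\MM)=\sum_im_i^2$. If $p$ is a prime and $p^k$ divides $\FSexp(\CC)$, then
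\[
 \frac{(1-\zeta_p)\dim(\CC)\dim(\MM)}{p^k}
\]
is an algebraic integer.
\end{thm}
\begin{proof}
By Proposition \ref{p:conn}(i), $D$ respects the relations \eqref{eq:coend} for $Q,Q'\in\{P,P\ot P\}$. So $D_\TT[g]=[Dg]$ defines an additive map $\TT\to\TT\ot\Omega$ with
\[
 D_\TT(tb)=D_\TT(t)\,b+t\,Db\quad(t\in\TT,\ b\in E),\qquad D_\TT\,\vartheta=\vartheta\,D_\TT .
\]
The second equation is the rule $D(g\ot\id_P)=Dg\ot\id_P$.

Write $\TT=eE^n$ for an idempotent matrix $e$, and regard endomorphisms of $\TT$ as matrices. Let $D_0$ be the map that applies $D$ to the coordinates of $E^n$. The map $D_1=D_\TT\,e+(1-e)D_0(1-e)$ satisfies the same Leibniz rule as $D_0$, and it commutes with $\vartheta$. So $\xi=D_0-D_1$ is a matrix over $E\ot\Omega$, and the entrywise derivative of $\vartheta$ is
\[
 D\vartheta=D_0\circ\vartheta-\vartheta\circ D_0=\xi\vartheta-\vartheta\xi .
\]
Let $Y\in\ZZ$ be simple, and let $\phi$ be as in Lemma \ref{l:tube}. Since $\phi$ commutes with $\vartheta$, we get $(a^{-1}\tr)(\phi\,D\vartheta)=0$. By Proposition \ref{p:conn}(ii), this says that
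\[
 \dim(\CC)\dim(\MM)\,\partial\theta_Y=0 .
\]
As $\FSexp(\CC)$ is the order of $\theta$, we can choose $Y$ so that $p^k$ divides the order of $\theta_Y$. Lemma \ref{l:fontaine} shows that the number in the theorem lies in $\ol\BZ_p$. This holds for every embedding $\ol\BQ\subset\ol\BQ_p$, and the number is clearly integral away from $p$.
\end{proof}

\begin{cor}\label{c:integer}
If $\dim(\CC)\dim(\MM)$ is a rational integer, then $\FSexp(\CC)$ divides $2\dim(\CC)\dim(\MM)$.
\end{cor}
\begin{proof}
The $p$-adic valuation of $1-\zeta_p$ is $1/(p-1)$. It is less than $1$ for odd $p$, and equal to $1$ for $p=2$.
\end{proof}

The corollary applies to every indecomposable semisimple module category over the representations of a semisimple quasi-Hopf algebra. Indeed, the Frobenius-Perron dimensions then give a module trace \cite{Sch}, and they can be scaled to coprime positive integers.

\begin{cor}\label{c:hopf}
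Let $H$ be a semisimple Hopf algebra over $\BC$. Then $\exp(H)$ divides $2\dim(H)$. If $\dim(H)$ is odd, then $\exp(H)$ divides $\dim(H)$.
\end{cor}
\begin{proof}
Let $\CC$ be the category of finite-dimensional $H$-modules with its canonical spherical structure. Then $\dim(\CC)=\dim(H)$, and $\FSexp(\CC)=\exp(H)$ by \cite[Section 5]{NS}. The forgetful functor makes the category of vector spaces a module category $\MM$. The antipode is an involution, so the ordinary trace is a module trace, and $\dim(\MM)=1$. Corollary \ref{c:integer} gives the first statement. If $\dim(H)$ is odd, so is $\exp(H)$, since it divides $\dim(H)^3$ \cite{EG}.
\end{proof}

We finish with two examples on the sharpness of Corollary \ref{c:integer}.

\begin{exmp}
Let $r$ divide $n$. Let $\CC$ be the category of $\BZ/n\BZ$-graded vector spaces, with an associator whose cohomology class has order $r$. This class is trivial on the subgroup of index $r$. Hence $\CC$ has a module category $\MM$ with $r$ simple objects of dimension $1$. By \cite[Theorem 9.2]{NS},
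\[
 \FSexp(\CC)=nr=\dim(\CC)\dim(\MM).
\]
So the odd part of the bound is attained for every pair $r\mid n$.
\end{exmp}

\begin{exmp}
The modular category attached to $\mathfrak{sl}_2$ at level $4$ has dimension $12$. It contains the representations of $\BZ/2\BZ$, and it has a simple object whose twist has order $8$. Its de-equivariantization $\CC$ has dimension $6$, and the modular category embeds in $Z(\CC)$. For $\MM=\CC$ we get $\dim(\CC)\dim(\MM)=36$, whereas $8$ divides $\FSexp(\CC)$. So the factor $2$ cannot be dropped from Corollary \ref{c:integer}. This category has a simple object of dimension $\sqrt3$, so it does not decide whether the factor can be dropped from Corollary \ref{c:hopf}, as Kashina's conjecture predicts.
\end{exmp}

\end{document}
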